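\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\hc}{\widehat{\mathrm{c}}}
\newcommand{\hch}{\widehat{\mathrm{ch}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\reg}{reg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{thm}

\title[A characterization of projective spaces and quadrics]{A characterization of projective spaces and quadrics among singular varieties}
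\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a terminal Fano variety homeomorphic to a projective space, or to a smooth quadric of dimension at least three, is isomorphic to it. More generally, this holds for klt varieties that are smooth in codimension two and whose canonical divisor is not ample. For this class of varieties it answers, in every dimension, a question of Greb, Kebekus and Peternell, whose results reach dimension five. The proof rests on a sharp upper bound for the second orbifold Chern character of a polarized klt variety with nef anticanonical divisor. The bound needs no stability assumption, and it is attained exactly by $(\bP^n,\sO(1))$ and by quasi-\'etale quotients of Abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

We show that projective spaces and smooth quadrics are determined by their topology among Fano varieties with terminal singularities. We deduce this from an inequality between the first two Chern characters of a klt variety, together with a description of its equality case. The model is the following classical result, due to Hirzebruch--Kodaira~\cite{HK57} and Yau~\cite{Yau77} for projective spaces and to Brieskorn~\cite{Bri64} for the smooth quadric $Q^n\subset\bP^{n+1}$.

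\begin{quote}
\emph{A compact K\"ahler manifold homeomorphic to $\bP^n$ is isomorphic to $\bP^n$. A compact K\"ahler manifold homeomorphic to $Q^n$, $n\geq3$, is isomorphic to $Q^n$ if $n$ is odd or if its canonical bundle is not ample.}
\end{quote}

Greb, Kebekus and Peternell~\cite[Sect.~4]{GKP23} asked whether the first statement survives for projective varieties with klt singularities. All our varieties are complex, and homeomorphisms refer to the Euclidean topology. A variety is \emph{smooth in codimension two} if its singular locus has codimension at least three. Terminal varieties have this property~\cite[Cor.~5.18]{KM98}.

\begin{thm}\label{main}
Let $M$ be $\bP^n$ or $Q^n$, with $n\geq3$. Let $X$ be a projective klt variety that is smooth in codimension two and homeomorphic to $M$. Assume that one of the following holds.
\begin{enumerate}
\item\label{notample} The canonical divisor $K_X$ is not ample.
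\item\label{odd} The dimension $n$ is odd and the singularities of $X$ are isolated.
\end{enumerate}
Then $X$ is isomorphic to $M$.
\end{thm}

A projective variety has a canonical piecewise linear structure, given by its semialgebraic triangulations. For homeomorphisms that respect this structure, the assumption in codimension two can be dropped.

\begin{cor}\label{PL}
A klt Fano variety that is PL homeomorphic to $\bP^n$ or to $Q^n$, $n\geq3$, is isomorphic to it.
\end{cor}

The only Pontryagin class used in case~(\ref{notample}) is the first one. It is controlled by the next theorem, where $\hc_i(X)$ denotes the $i$-th orbifold Chern class, or $\bQ$-Chern class, of the tangent sheaf (see Section~\ref{prelim}). By a \emph{torus quotient} we mean the quotient of an Abelian variety by a finite group acting freely in codimension one.

\begin{thm}\label{ineq}
Let $X$ be a projective klt variety of dimension $n\geq2$ with $-K_X$ nef, and let $H$ be an ample Cartier divisor. Then
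\begin{equation}\label{eq:ineq}
\bigl(\hc_1^{\,2}(X)-2\,\hc_2(X)\bigr)\cdot H^{n-2}\ \leq\ -K_X\cdot H^{n-1}.
\end{equation}
Equality holds if and only if $(X,\sO_X(H))\cong(\bP^n,\sO(1))$ or $X$ is a torus quotient.
\end{thm}

This gives an analogue, for the second Chern character, of the Kobayashi--Ochiai characterization of $\bP^n$ by its first Chern class~\cite{KO73}.

\begin{cor}\label{KO}
In the setting of Theorem~\ref{ineq}, we have
\[
\bigl(\hc_1^{\,2}(X)-2\,\hc_2(X)\bigr)\cdot H^{n-2}\geq n\cdot H^n
\]
if and only if $(X,\sO_X(H))\cong(\bP^n,\sO(1))$.
\end{cor}

For $M=\bP^n$, Theorem~\ref{main} is due to Greb, Kebekus and Peternell when $n=3$, and when $n=4,5$ and $K_X$ is not ample~\cite[Sect.~4]{GKP23}. Their paper leaves higher dimensions open. The difficulty is that the argument of Hirzebruch and Kodaira recovers the whole Hilbert polynomial from the canonical class and the Pontryagin classes. On a singular variety, Riemann--Roch acquires correction terms in all degrees up to the dimension of the singular locus. Our proof of case~(\ref{notample}) does not require any control of these terms. Case~(\ref{odd}) reduces to case~(\ref{notample}) by the classical argument, because the only correction term is then killed by Serre duality.

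Theorem~\ref{ineq} extends the characterization of torus quotients by Lu and Taji~\cite{LT18}, which is its equality statement for $K_X\equiv0$ and which was obtained in~\cite{GKP16} for varieties smooth in codimension two. Earlier characterizations of $\bP^n$ and its quotients by $\bQ$-Chern classes assume that the canonical extension of the tangent sheaf is semistable~\cite{GKP22}. A semistability assumption also appears in the rigidity theorem of H\"oring and Peternell for klt degenerations of $\bP^n$~\cite{HP24}. No such property is known a priori for a variety that is merely homeomorphic to $\bP^n$.

We therefore work with the Harder--Narasimhan filtration of the tangent sheaf. Estimating the second Chern class by applying Bogomolov's inequality to its graded pieces is an idea of Miyaoka~\cite{Miy87}, developed by Langer~\cite{Lan04} and used by Ou~\cite{Ou23} for nef anticanonical divisors. Our observation is that a theorem of Ou and a theorem of H\"oring~\cite{Hor14} together confine the normalized slopes to the interval $[0,1]$, unless $X$ is a projective space, and that the resulting estimate is sharp. The equality case, which we need for quadrics, is handled with the flatness criterion of~\cite{LT18} and the results of~\cite{GKKP11} on differential forms.

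\begin{rem}[The assumption in codimension two]
Smoothness in codimension two is listed in~\cite[Prop.~4.4]{GKP23} as a property of every klt variety homeomorphic to $\bP^n$. We do not use that assertion, and we keep the property as a hypothesis, because it does not follow from $X$ being a topological manifold. Indeed, the link of the surface singularity $E_8$ is the Poincar\'e homology sphere. By the double suspension theorem~\cite{Can79,Edw06}, the product of this singularity with $\bC^{n-2}$ is a topological manifold for all $n\geq3$.
\end{rem}

\begin{rem}[What remains open]
We do not exclude the possibility that $K_X$ is ample when $n$ is even or when the singularities are not isolated. For even-dimensional quadrics, this possibility was left open by Brieskorn already for smooth $X$. On the other hand, homeomorphism cannot be weakened to homotopy equivalence in Theorem~\ref{main}, see Example~\ref{homotopy}.
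\end{rem}

\section{Preliminaries on $\bQ$-Chern classes and slopes}\label{prelim}

In this section we fix notation, state the results that we quote, and record a form of the Bogomolov inequality for sheaves that need not be semistable. Throughout, $X$ is a projective klt variety of dimension $n\geq2$, $H$ is an ample Cartier divisor on $X$, and $d:=H^n$. We write $\sT_X:=(\Omega^1_X)^*$, and $f^{[*]}\sE:=(f^*\sE)^{**}$ for the reflexive pull-back. The slope of a non-zero torsion-free sheaf $\sF$ is normalized as
\[
\mu(\sF):=\frac{\mathrm{c}_1(\sF)\cdot H^{n-1}}{d\cdot\rank\sF},
\]
so that $\mu(\sO_X(H))=1$. Semistability always refers to this slope.

\subsection{$\bQ$-Chern numbers}\label{numbers}
A klt variety has quotient singularities outside a closed subset of codimension at least three~\cite[Sect.~9]{GKKP11}. Let $S\subset X$ be the intersection of $n-2$ general members of $|mH|$, with $m\gg0$. Then $S$ is a normal surface with quotient singularities. A given reflexive sheaf $\sE$ on $X$ restricts to a reflexive sheaf on $S$, whose reflexive pull-backs to the smooth local uniformizing charts are locally free. The Chern numbers of this orbifold vector bundle, divided by $m^{n-2}$, define $\hc_1^{\,2}(\sE)\cdot H^{n-2}$ and $\hc_2(\sE)\cdot H^{n-2}$. We put
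\[
\hch_2:=\tfrac12\bigl(\hc_1^{\,2}-2\,\hc_2\bigr).
\]
See~\cite[Sect.~2]{LT18} for details. If $X$ is smooth in codimension two, then $S\subset X_{\reg}$ and these are ordinary Chern numbers.

If $\sE$ is semistable, then so is $\sE|_S$, by Flenner's theorem~\cite{Fle84}. The Bogomolov inequality on surfaces with quotient singularities~\cite[Lem.~2.5]{Kaw92} then gives the following.

\begin{prop}\label{bogomolov}
A semistable reflexive sheaf $\sE$ of rank $r$ satisfies
\[
2\,\hch_2(\sE)\cdot H^{n-2}\leq\frac1r\,\hc_1^{\,2}(\sE)\cdot H^{n-2}.
\]
\end{prop}

\subsection{Flat sheaves and Fano varieties}
We use two results on the vanishing of $\bQ$-Chern numbers.

\begin{thm}[Lu--Taji {\cite[Thms.~1.2 and~1.4]{LT18}}]\label{LT}
\leavevmode
\begin{enumerate}
\item\label{LT1} The variety $X$ is a torus quotient if and only if $K_X\equiv0$ and $\hc_2(X)\cdot H^{n-2}=0$.
\item\label{LT2} Let $\sG$ be a semistable reflexive sheaf with $\mathrm{c}_1(\sG)\cdot H^{n-1}=0$ and $\hch_2(\sG)\cdot H^{n-2}=0$. Then there is a finite Galois cover $f\colon Y\to X$, \'etale over $X_{\reg}$, such that $f^{[*]}\sG$ is locally free and given by a representation of $\pi_1(Y)$.
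\end{enumerate}
\end{thm}

We also need the following facts.

\begin{thm}\label{fano}
Let $Y$ be a projective klt variety.
\begin{enumerate}
\item\label{fano1} If $-K_Y$ is ample, then $Y$ is simply connected~\cite{Tak00} and rationally connected~\cite{Zha06}, and $H^0(Y_{\reg},\Omega^1_{Y_{\reg}})=0$~\cite[Thm.~5.1]{GKKP11}.
\item\label{fano2} If $\sT_Y$ is locally free, then $Y$ is smooth~\cite[Thm.~6.1]{GKKP11}.
\end{enumerate}
\end{thm}

\subsection{Slopes of the tangent sheaf}
The next proposition combines two known positivity theorems.

\begin{prop}\label{slopes}
\leavevmode
\begin{enumerate}
\item If $X\not\cong\bP^n$, then every non-zero subsheaf $\sF\subset\sT_X$ satisfies $\mu(\sF)\leq1$.
\item If $-K_X$ is nef, then every non-zero torsion-free quotient $\sQ$ of $\sT_X$ satisfies $\mu(\sQ)\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
H\"oring's theorem~\cite[Thm.~1.1]{Hor14} applies to any normal projective variety other than $\bP^n$ and any ample Cartier divisor $H$. It states that $\Omega^1_X\otimes\sO_X(H)$ is nef on a general curve $C$ cut out by high multiples of $H$. The map from this bundle to $\sF^*\otimes\sO_X(H)|_C$ is generically surjective. The target therefore has non-negative degree, which is the first assertion.

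Ou's theorem~\cite{Ou23} applies to any $\bQ$-factorial log canonical projective variety $X'$ with $-K_{X'}$ nef. It states that $\sT_{X'}$ is generically nef. In particular, $\mathrm{c}_1(\sQ')\cdot A^{n-1}\geq0$ for every torsion-free quotient $\sQ'$ of $\sT_{X'}$ and every ample $\bQ$-divisor $A$. Take for $\pi\colon X'\to X$ a small $\bQ$-factorialization~\cite[Cor.~1.4.3]{BCHM10}. Then $X'$ is klt and $K_{X'}=\pi^*K_X$. As $\pi$ is an isomorphism in codimension one, $\sQ$ determines a quotient $\sQ'$ of $\sT_{X'}$. Letting $A$ tend to $\pi^*H$ gives the second assertion.
\end{proof}

\subsection{The Bogomolov inequality for unstable sheaves}
Let $\sE$ be a reflexive sheaf, with Harder--Narasimhan filtration
\[
0=\sE_0\subset\sE_1\subset\dots\subset\sE_k=\sE .
\]
Put $\sQ_i:=(\sE_i/\sE_{i-1})^{**}$, $r_i:=\rank\sQ_i$ and $\mu_i:=\mu(\sQ_i)$. The sheaves $\sQ_i$ are semistable, and $\mu_1>\dots>\mu_k$. The following estimate is standard (compare~\cite{Miy87} and~\cite[Thm.~5.1]{Lan04}). We give the proof because we need the equality case.

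\begin{lem}\label{HN}
We have
\begin{equation}\label{eq:HN}
2\,\hch_2(\sE)\cdot H^{n-2}\leq d\sum_i r_i\mu_i^2 .
\end{equation}
If equality holds, then for every $i$,
\begin{equation}\label{eq:HNeq}
2\,\hch_2(\sQ_i)\cdot H^{n-2}=d\,r_i\mu_i^2
\qquad\text{and}\qquad
\mathrm{c}_1(\sQ_i|_S)\equiv r_i\mu_i\,H|_S,
\end{equation}
where $S$ is a general surface as in Section~\ref{numbers}.
\end{lem}

\begin{proof}
Each $\sE_i$ is saturated in $\sE$, hence reflexive. Consider a smooth uniformizing chart of $S$, and denote reflexive pull-backs to it by a tilde. The sheaves $\widetilde\sE_i$ and $\widetilde\sQ_i$ are locally free. The quotient $\widetilde\sE_i/\widetilde\sE_{i-1}$ has projective dimension at most one and agrees with $\widetilde\sQ_i$ outside a finite set. It is therefore torsion-free, and embeds in $\widetilde\sQ_i$ with cokernel of finite length. The $\bQ$-Chern character is additive on sequences that are exact in the charts, and $\hch_2$ of a sheaf of finite length is non-negative (cf.~\cite[Sect.~4.1]{LT18}). Hence
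\begin{equation}\label{eq:sub}
\hch_2(\sE)\cdot H^{n-2}\leq\sum_i\hch_2(\sQ_i)\cdot H^{n-2}.
\end{equation}
By Proposition~\ref{bogomolov} and the Hodge index theorem on the $\bQ$-factorial surface $S$,
\begin{equation}\label{eq:hodge}
2\,\hch_2(\sQ_i)\cdot H^{n-2}
\leq\frac{\hc_1^{\,2}(\sQ_i)\cdot H^{n-2}}{r_i}
\leq\frac{\bigl(\mathrm{c}_1(\sQ_i)\cdot H^{n-1}\bigr)^2}{r_i\,d}
=d\,r_i\mu_i^2 .
\end{equation}
Together these give~\eqref{eq:HN}. If~\eqref{eq:HN} is an equality, then so are both inequalities in~\eqref{eq:hodge}, for every $i$. Equality in the Hodge index theorem means that $\mathrm{c}_1(\sQ_i|_S)$ is numerically proportional to $H|_S$. This proves~\eqref{eq:HNeq}.
\end{proof}

\section{The second Chern character of varieties with nef anticanonical divisor}

This section contains the proofs of Theorem~\ref{ineq} and Corollary~\ref{KO}. We abbreviate the two sides of~\eqref{eq:ineq} by
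\[
p:=2\,\hch_2(\sT_X)\cdot H^{n-2},\qquad \kappa:=-K_X\cdot H^{n-1}.
\]
For $(X,\sO_X(H))=(\bP^n,\sO(a))$ we have
\[
p=(n+1)a^{n-2},\qquad \kappa=(n+1)a^{n-1},\qquad d=a^n .
\]
Thus $p\leq\kappa$, and each of the conditions $p=\kappa$ and $p\geq nd$ is equivalent to $a=1$. Both statements therefore hold for projective spaces.

\subsection{General setup}
It remains to consider the following situation.

\begin{setup}\label{setup}
Let $X\not\cong\bP^n$ be as in Theorem~\ref{ineq}. Let $\sQ_i$, $r_i$ and $\mu_i$, for $1\leq i\leq k$, be the data attached to the Harder--Narasimhan filtration of $\sT_X$. By Proposition~\ref{slopes},
\[
1\geq\mu_1>\dots>\mu_k\geq0 .
\]
In particular $\mu_i^2\leq\mu_i\leq1$, and Lemma~\ref{HN} gives
\begin{equation}\label{eq:chain}
p\ \leq\ d\sum_i r_i\mu_i^2\ \leq\ d\sum_i r_i\mu_i\ =\ \kappa\ \leq\ nd .
\end{equation}
\end{setup}

\subsection{Proof of Theorem~\ref{ineq}}
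The inequality $p\leq\kappa$ is part of~\eqref{eq:chain}. For a torus quotient we have $p=\kappa=0$, by Theorem~\ref{LT}(\ref{LT1}). Assume conversely that $p=\kappa$ in Setup~\ref{setup}. We must show that $X$ is a torus quotient.

By~\eqref{eq:chain}, every $\mu_i$ equals $0$ or $1$, and equality holds in Lemma~\ref{HN}. Put $q:=\sum_i r_i\mu_i$. Summing the second relation in~\eqref{eq:HNeq} over $i$, we find that the $\bQ$-Cartier divisor $D:=K_X+qH$ is numerically trivial on $S$. Hence
\[
D\cdot H^{n-1}=D^2\cdot H^{n-2}=0 .
\]
By the Hodge index theorem~\cite[Ch.~I, \S4]{Kle66}, this implies $D\equiv0$, that is,
\[
-K_X\equiv qH .
\]
If $q=0$, then $K_X\equiv0$ and $\hc_2(X)\cdot H^{n-2}=-p/2=0$. In this case $X$ is a torus quotient by Theorem~\ref{LT}(\ref{LT1}).

Suppose for a contradiction that $q>0$, so that $-K_X$ is ample. Since $\mu_k$ is an integer, we can form the semistable reflexive sheaf
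\[
\sG:=\sQ_k\otimes\sO_X(-\mu_kH).
\]
It has slope zero, and the first relation in~\eqref{eq:HNeq} gives
\[
2\,\hch_2(\sG)\cdot H^{n-2}
= d\,r_k\mu_k^2-2\mu_k\cdot d\,r_k\mu_k+d\,r_k\mu_k^2=0 .
\]
Let $f\colon Y\to X$ be the cover provided by Theorem~\ref{LT}(\ref{LT2}). As $f$ is \'etale in codimension one, $Y$ is klt~\cite[Prop.~5.20]{KM98}, the divisor $-K_Y=-f^*K_X$ is ample, and $\sT_Y=f^{[*]}\sT_X$. By Theorem~\ref{fano}(\ref{fano1}), $Y$ is simply connected. The flat sheaf $f^{[*]}\sG$ is therefore trivial:
\[
f^{[*]}\sQ_k\cong\sO_Y(\mu_kf^*H)^{\oplus r_k}.
\]

If $\mu_k=0$, we obtain a generically surjective map $\sT_Y\to\sO_Y^{\oplus r_k}$. Its components are non-zero $1$-forms on $Y_{\reg}$, contrary to Theorem~\ref{fano}(\ref{fano1}).

If $\mu_k=1$, then $k=1$ and $\sT_Y\cong\sO_Y(f^*H)^{\oplus n}$. By Theorem~\ref{fano}(\ref{fano2}), $Y$ is smooth. Since $n\geq2$, Kodaira vanishing gives
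\[
H^1(Y,\Omega^1_Y)=H^1\bigl(Y,\sO_Y(-f^*H)\bigr)^{\oplus n}=0,
\]
which is impossible on a projective manifold. \qed

\subsection{Proof of Corollary~\ref{KO}}
Suppose that $p\geq nd$ in Setup~\ref{setup}. By~\eqref{eq:chain}, $p=\kappa=nd$. Theorem~\ref{ineq} then shows that $X$ is a torus quotient. This gives $\kappa=0$, a contradiction. \qed

\begin{rem}
The equality statement of Theorem~\ref{ineq} fails for log canonical varieties. Let $X$ be the normal projective cone over a polarized Abelian variety of dimension $n-1\geq2$, and let $H$ be the divisor at infinity. Away from the vertex, $\sT_X$ is an extension of $\sO_X^{\oplus(n-1)}$ by $\sO_X(H)$. Hence $-K_X\sim H$ and $p=\kappa=d$.
\end{rem}

\section{Varieties homeomorphic to projective spaces and quadrics}

We now prove Theorem~\ref{main} and Corollary~\ref{PL}. Let $h_M$ be the hyperplane class of $M$. It generates $H^2(M,\bZ)$, since $n\geq3$. Write $\mathrm{c}_1(M)=\iota\,h_M$ and $\mathrm{p}_1(M)=\lambda\,h_M^2$. The relevant invariants are as follows.
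\[
\begin{array}{c|c|c|c|c}
M & h_M^n & \iota & \text{total Pontryagin class} & \lambda\\ \hline
\bP^n & 1 & n+1 & (1+h_M^2)^{n+1} & n+1\\
Q^n & 2 & n & (1+h_M^2)^{n+2}(1+4h_M^2)^{-1} & n-2
\end{array}
\]

\subsection{Preparation for the proof of Theorem~\ref{main}}
Let $X$ be a projective klt variety that is smooth in codimension two, and let $\varphi\colon X\to M$ be a homeomorphism. Write $U:=X_{\reg}$ and $Z:=X\setminus U$.

The singularities of $X$ are rational, hence Cohen--Macaulay~\cite[Thm.~5.22]{KM98} and Du Bois~\cite{Kov99}. In particular, the natural ring homomorphism
\[
\rho\colon H^*(X,\bC)\longrightarrow H^*(X,\sO_X)
\]
is surjective. We also use that a homeomorphism between smooth manifolds, compact or not, preserves the Stiefel--Whitney classes (Thom) and the rational Pontryagin classes (Novikov~\cite{Nov65}, see also~\cite{KS77}). For $M=\bP^n$, the following lemma should be compared with~\cite[Sect.~4]{GKP23}.

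\begin{lem}\label{topology}
There are an ample Cartier divisor $H$ on $X$, with class $h$, and an integer $r$ such that the following hold.
\begin{enumerate}
\item\label{top1} We have $h=\pm\varphi^*h_M$ and $d:=H^n=h_M^n$.
\item\label{top2} We have $-K_X\sim rH$ and $r\equiv\iota \pmod 2$.
\item\label{top3} The rational Pontryagin classes of $U$ are the restrictions of the classes $\varphi^*\mathrm{p}_j(M)$. In particular,
\[
\bigl(\hc_1^{\,2}(X)-2\,\hc_2(X)\bigr)\cdot H^{n-2}=\lambda\,d .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $h$ be the generator of $H^2(X,\bZ)\cong\bZ$ of which the ample classes are positive multiples. Its image in the vector space $H^2(X,\sO_X)$ is torsion, hence zero. By the exponential sequence and GAGA, $h$ is the class of a Cartier divisor $H$. This divisor is ample, because ampleness is a numerical property. The numbers $H^n$ and $h_M^n$ are positive and agree up to sign. This proves~(\ref{top1}).

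The space $X$ is a closed oriented topological manifold, and $Z$ is a compact polyhedron of real dimension at most $2n-6$. For $R=\bZ$ or $\bZ/2$, duality gives
\[
H^i(X,U;R)\cong H_{2n-i}(Z;R)=0\qquad\text{for } i\leq5 .
\]
So the restriction $H^2(X,R)\to H^2(U,R)$ is bijective. In particular, $\mathrm{c}_1(U)=r\,h|_U$ for some integer $r$. The map $\varphi$ restricts to a homeomorphism of $U$ onto an open subset of $M$. Comparing second Stiefel--Whitney classes gives $r\equiv\iota\pmod2$.

Since $\rho$ is surjective, $H^1(X,\sO_X)=0$. As $X$ is Cohen--Macaulay and $Z$ has codimension at least three, $H^1(U,\sO_U)=0$ holds as well, in the analytic category. The line bundle $\sO_U(K_U+rH)$ has zero first Chern class, so it is holomorphically trivial. By reflexivity and GAGA, $K_X+rH\sim0$. This proves~(\ref{top2}).

The first assertion of~(\ref{top3}) is the topological invariance of rational Pontryagin classes, applied to $\varphi|_U$. It gives
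\[
\mathrm{c}_1(U)^2-2\,\mathrm{c}_2(U)=\mathrm{p}_1(U)=\lambda\,h^2|_U\quad\text{in } H^4(U,\bQ).
\]
The surface $S$ of Section~\ref{numbers} lies in $U$. Integrating over $S$ gives the second assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{main} when $K_X$ is not ample}\label{case1}
By Lemma~\ref{topology}(\ref{top2}), the assumption means that $r\geq0$. So $-K_X$ is nef.

Let $M=\bP^n$. Then $\lambda=n+1$, so Lemma~\ref{topology}(\ref{top3}) and Corollary~\ref{KO} show that $X\cong\bP^n$.

Now let $M=Q^n$. Then $X\not\cong\bP^n$, because the generator $h$ satisfies $h^n=2$. We are thus in Setup~\ref{setup}, with $p=(n-2)d$ and $\kappa=rd$. By~\eqref{eq:chain},
\[
n-2\leq r\leq n .
\]
In particular $r>0$, so $X$ is not a torus quotient. The inequality in Theorem~\ref{ineq} is therefore strict, that is, $r>n-2$. Since $r\equiv n\pmod2$, we conclude that $r=n$.

We finish with the argument of Kobayashi and Ochiai. Let $P(t):=\chi(X,\sO_X(tH))$. By Kawamata--Viehweg vanishing, $P(t)=h^0(X,\sO_X(tH))$ for all integers $t>-n$. Hence $P$ vanishes at $-1,\dots,-(n-1)$, and $P(0)=1$. Its leading coefficient is $2/n!$, so
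\[
P(t)=\frac{2t+n}{n}\binom{t+n-1}{n-1}.
\]
Thus $h^0(X,\sO_X(H))=n+2$, and the $\Delta$-genus $n+H^n-h^0(X,\sO_X(H))$ is zero. By a theorem of Fujita~\cite[Ch.~I, \S5]{Fuj90}, an ample divisor of $\Delta$-genus zero is very ample. So $X$ is an irreducible quadric in $\bP^{n+1}$, of some rank $s\geq3$.

Suppose that $X$ is singular, that is, $s\leq n+1$. Near a singular point, $X$ is the product of $\bC^{n+1-s}$ and the affine cone $\{z_1^2+\dots+z_s^2=0\}$. The link of this cone is the Stiefel manifold $V_2(\bR^s)$. It has dimension $2s-3$, and $H_{s-2}(V_2(\bR^s),\bZ)$ is $\bZ$ or $\bZ/2$. The link is thus not a homology sphere, and the local homology of $X$ is not that of a manifold. This contradiction shows that $X\cong Q^n$. \qed

\subsection{Proof of Theorem~\ref{main} for isolated singularities in odd dimension}
By Section~\ref{case1}, it suffices to show that $r\geq0$.

The $\widehat A$-class of $M$ is a polynomial in $h_M^2$. Let $\alpha$ be the same polynomial evaluated at $h^2$. By Lemma~\ref{topology}, the Todd class of $U$ is the restriction of $e^{rh/2}\alpha$. Consider the polynomials
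\[
P(t):=\chi(X,\sO_X(tH)),\qquad R(t):=\int_X e^{(t+r/2)h}\,\alpha .
\]
Since $h^n=h_M^n$, Riemann--Roch on $M$ gives $R(t)=\chi(M,\sO_M(t+a))$, where $a:=(r-\iota)/2$ is an integer.

Fix $m\gg0$ and a general member $D\in|mH|$. As $Z$ is finite, $D$ is smooth and contained in $U$. Riemann--Roch on $D$ gives
\[
P(t)-P(t-m)=\chi(D,\sO_D(tH))
=\int_D e^{(t+r/2)h}\,\alpha\cdot\frac{1-e^{-mh}}{mh}
=R(t)-R(t-m).
\]
So the polynomial $P-R$ is periodic, hence equal to a constant $c$. Serre duality on the Cohen--Macaulay variety $X$ gives $P(-r-t)=(-1)^nP(t)$. The polynomial $R$ has the same symmetry, because $\alpha$ is even in $h$. As $n$ is odd, we get $c=-c$. Therefore $P=R$.

For odd $n$, the algebra $H^*(X,\bC)$ is generated by $h$. Since $\rho$ is surjective and $\rho(h)=0$, we have $H^i(X,\sO_X)=0$ for all $i>0$. Consequently
\[
1=P(0)=R(0)=\chi(M,\sO_M(a)).
\]
If $r<0$, then $a<0$, and Kodaira vanishing gives $\chi(M,\sO_M(a))=-h^n(M,\sO_M(a))\leq0$. This is a contradiction, so $r\geq0$. \qed

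\subsection{Proof of Corollary~\ref{PL}}
By Theorem~\ref{main}(\ref{notample}), it suffices to show that a klt variety $X$ which is a PL manifold is smooth in codimension two. Suppose that its singular locus has a component of codimension two. Near a general point $x$ of that component, $X$ is analytically isomorphic to $(\bC^2/G)\times\bC^{n-2}$, where $G\subset\mathrm{U}(2)$ is a non-trivial finite group acting freely on $S^3$. Subanalytic triangulations are unique up to PL homeomorphism~\cite{SY84}. The link of $x$ is therefore PL homeomorphic to the join $S^{2n-5}*(S^3/G)$, and this join must be a PL sphere. It contains $S^3/G$ as the link of a simplex, and links of simplices in a PL sphere are spheres. This contradicts $\pi_1(S^3/G)=G\neq1$. \qed

\medskip

We close by showing that the homotopy type alone does not determine $\bP^n$ among terminal Fano varieties. Chain polynomials like the one below were used by Barthel and Dimca~\cite{BD94} to construct hypersurfaces with the homology of a projective space.

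\begin{example}\label{homotopy}
For $n\geq1$, let $X_n\subset\bP(1^n,2,3)$ be the sextic hypersurface
\[
z^2+y^3+x_1^5x_2+x_2^5x_3+\dots+x_{n-1}^5x_n=0 .
\]
It avoids the singular points of the ambient space, so $\sO(1)$ restricts to a line bundle. The class $h$ of this line bundle satisfies $h^n=1$. We claim that for $n\geq3$, the variety $X_n$ is a singular terminal Fano variety and a topological manifold homotopy equivalent to $\bP^n$.

Let $n\geq2$. The only singular point of $X_n$ is the origin of the affine chart
\[
C_n:=\{x_n=1\}=\{z^2+y^3+g=0\},\qquad g:=x_1^5x_2+\dots+x_{n-2}^5x_{n-1}+x_{n-1}^5 .
\]
The polynomial $g$ has an isolated critical point, and is weighted homogeneous of degree one for positive weights in $\bZ[1/5]$. By the Thom--Sebastiani theorem, each monodromy eigenvalue of $z^2+y^3+g$ has order $6\cdot5^j$ for some $j\geq0$. These orders are not prime powers, so the characteristic polynomial of the monodromy takes the value $1$ at $1$. Hence $C_n$ is the open cone over an integral homology sphere, and this link is homeomorphic to a sphere when $n\geq3$~\cite[\S8]{Mil68}. So $X_n$ is a topological manifold for $n\geq3$.

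We have $X_n\setminus C_n=X_{n-1}$, and the cuspidal curve $X_1$ is homeomorphic to $S^2$. By induction, $X_n$ has the integral cohomology groups of $\bP^n$. Since $h^n=1$, its cohomology ring is $\bZ[h]/(h^{n+1})$.

The surface $C_2$ is the singularity $E_8$, and for $n\geq3$ the divisor $\{x_1=0\}\subset C_n$ is isomorphic to $C_{n-1}$. By inversion of adjunction~\cite{EM04}, the minimal log discrepancy of $C_n$ at the origin is at least $n-1$. Thus $X_n$ is terminal for $n\geq3$. By adjunction, $-K_{X_n}$ has class $(n-1)h$. So $X_n$ is Fano, and in particular simply connected. The map $X_n\to\bP^n$ classifying $h$ is then a homotopy equivalence, by Whitehead's theorem.

In accordance with Corollary~\ref{KO}, the first Pontryagin class of the smooth locus of $X_n$ is $(n+2^2+3^2-6^2)h^2=(n-23)h^2$.
\end{example}

\end{document}
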